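\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\GG}{\mathrm{G}}
\newcommand{\OO}{\mathrm{O}}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hofib}{hofib}

\begin{document}

\title{Busemann $G$-spaces and the Kirby--Siebenmann invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological manifold which carries the metric of a Busemann $G$-space has zero Kirby--Siebenmann invariant. No curvature, convexity or differentiability assumption is made. Hence every such manifold of dimension other than four admits a PL structure, and the converse of the Busemann conjecture fails in every dimension $n\geq 4$. In dimensions five, six and seven, a connected manifold carries such a metric if and only if it is smoothable. We also exhibit, in every dimension $n\geq 8$, a closed PL manifold which carries no such metric.
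\end{abstract}

\maketitle

\section{Introduction}

A \emph{Busemann $G$-space} is a complete, locally compact geodesic space in which short segments can be prolonged, and in one way only (the axioms are recalled in Section 2). Busemann \cite{Bus1} designed these spaces in order to do Finsler geometry without derivatives, and he conjectured that the finite-dimensional ones are topological manifolds. This is known in dimensions at most four \cite{Bus1,Kra,Thu}, under a one-sided bound on the Aleksandrov curvature \cite{Ber1,Ber2}, and for nonpositive curvature in Busemann's sense \cite{And}. Fujioka and Gu \cite{FG2} recently proved it for all $G$-spaces whose small balls are convex.

Here we study the converse problem. Call a metric on a manifold a \emph{$G$-metric} if it induces the given topology and satisfies Busemann's axioms. \emph{Does every connected topological manifold carry a $G$-metric? If not, which ones do?} Smooth manifolds do, because they have complete Riemannian metrics. The known theorems in the opposite direction obtain a differentiable structure from an additional hypothesis on the metric, such as differentiability \cite{Bus2} or a curvature bound \cite{Ber1,Ber2}; see also \cite{FG1}. We know of no earlier obstruction that uses the axioms alone. Existence, local uniqueness and extendibility of geodesics do not force a PL structure, since hyperbolization produces locally CAT(0) manifolds that have none \cite{DJ}. We shall see that uniqueness of the extension changes the answer.

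Our starting point is an idea of Berestovski\u\i, Halverson and Repov\v s \cite{BHR}. They showed that the antipodal map of a small ball depends continuously on the center, and they used antipodal maps with moving centers to prove that small spheres are homogeneous in locally $G$-homogeneous spaces. We use the whole family of antipodal maps at once. In the coordinates (midpoint, endpoint) on $M\times M$, this family is the flip $(x,y)\mapsto(y,x)$. It therefore allows one to twist the tangent microbundle of $M$ by a double covering without increasing the rank. For a vector bundle this is the tensor product with a line bundle. For a topological bundle it turns out to be a real restriction.

To detect the restriction we use the work of Weiss and Williams \cite{WW} on the spaces $\Top/\Top(r)$, in the form given to it by orthogonal calculus \cite{Wei2}. The nontriviality statement of Section 5 is closely related to the theorem of Weiss \cite{Wei1} on the Gromoll filtration of Milnor's spheres. We prove it here because we also need the Kirby--Siebenmann class. Embeddings without normal microbundles go back to Rourke and Sanderson \cite{RS}. Kupers \cite{Kup} showed that the Fulton--MacPherson compactification has no natural extension to topological manifolds. Our obstruction also concerns a neighborhood of the diagonal, but it applies to a single manifold and assumes no naturality.

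Manifolds are separable, metrizable and without boundary, and $\ks(M)\in H^4(M;\F)$ is the Kirby--Siebenmann invariant. Our main results are the following.

\begin{thm}\label{main}
If a topological manifold $M$ carries a $G$-metric, then $\ks(M)=0$. In particular, if $\dim M\neq 4$, then $M$ admits a PL structure.
\end{thm}

\begin{thm}\label{low}
A connected topological manifold of dimension $5$, $6$ or $7$ carries a $G$-metric if and only if it admits a smooth structure.
\end{thm}

\begin{thm}\label{ex}
For every $n\geq 4$ there is a closed connected $n$-manifold which carries no $G$-metric. For $n\geq 8$ it can be chosen to be a PL manifold.
\end{thm}

We do not obtain a complete characterization for $n=4$ or $n\geq 8$. The remaining questions are stated in the Epilogue.

\section{Preliminaries}

\begin{defn}\label{bus}
A metric space $(M,\operatorname{dist})$ is a \emph{Busemann $G$-space} if it satisfies the four conditions below. We write $|xy|$ for the distance, and $x-y-z$ if $x,y,z$ are distinct and $|xy|+|yz|=|xz|$.
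\begin{enumerate}
\item[(i)] For $x\neq z$ there is $y$ with $x-y-z$.
\item[(ii)] Closed bounded sets are compact.
\item[(iii)] Each point $w$ is the center of an open ball such that, for all $x\neq y$ in the ball, there is $z$ in the ball with $x-y-z$.
\item[(iv)] If $x-y-z_1$, $x-y-z_2$ and $|yz_1|=|yz_2|$, then $z_1=z_2$.
\end{enumerate}
\end{defn}

\begin{remark}\label{rho}
Let $\rho(w)\in(0,\infty]$ be the supremum of the radii allowed in (iii). The function $\rho$ is continuous, and if $|xy|<\rho(x)$, then $x$ and $y$ are joined by exactly one segment; see \cite[Sections 2 and 3]{BHR}.
\end{remark}

Cohomology has coefficients in $\F$ unless others are shown. An \emph{$\R^r$-bundle} is a fiber bundle with fiber $\R^r$ and a zero section. By \cite{Kis} we need not distinguish these from microbundles. We write $\sim$ for stable isomorphism and use additive notation for stable classes.

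For a finite-dimensional inner product space $V$, let $\Top(V)$ be the group of homeomorphisms of $V$ fixing $0$. Let $\GG(V)$ be the monoid of maps $f:V\to V$ such that $f^{-1}(0)=\{0\}$ and $f$ is a homotopy equivalence of $V-\{0\}$. Then $\OO(V)\subset\Top(V)\subset\GG(V)$, and all three are functors on isometric embeddings, by taking products with the identity. Quotients mean homotopy fibers of the maps of classifying spaces. Thus a map $x:Y\to\GG/\Top$ is a stable topological bundle with a fiber homotopy trivialization. We denote the stable bundle alone by $[x]$.

We shall use the following classical facts.

\begin{enumerate}
\item[(T1)] The class $\ks$ is additive, and it is the only obstruction to lifting from $B\Top$ to $B\PL$. A manifold of dimension at least $5$ with $\ks=0$ has a PL structure. The space $\PL/\OO$ is $6$-connected, so PL manifolds of dimension at most $7$ are smoothable. The groups $\pi_i(\Top/\OO)$ are finite \cite{KS}.
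\item[(T2)] For $d\geq 4$, every stable topological bundle over $S^d$ is represented by an $\R^d$-bundle. This follows from the stability theorem for $\Top(d)/\OO(d)$; see \cite[Essay V]{KS} for $d\geq5$ and \cite[Section 8.7]{FQ} for $d=4$.
\item[(T3)] There are classes $\ell_{4i}\in H^{4i}(\GG/\Top;\Z_{(2)})$ and $K_{4i-2}\in H^{4i-2}(\GG/\Top)$ which define a $2$-local equivalence of $\GG/\Top$ with a product of Eilenberg--MacLane spaces. Rationally, $1+8\sum\ell_{4i}$ is the Hirzebruch class $L$, up to the convention of inverting the bundle \cite{MS,MM}. If $4\mid d$, then $\pi_d(\GG/\Top)\cong\Z$ and $\ell_d$ takes the value $\pm1$ on a generator. For $d=4$ a generator has $\ks\neq0$ \cite{KS}.
\item[(T4)] The map $\GG(\R^r)/\OO(\R^r)\to\GG/\OO$ is $(2r-3)$-connected \cite{Hae}.
\item[(T5)] Let $X$ be a closed smooth manifold of dimension at least $5$, and $P$ a connected pointed finite complex. A pointed map from $P$ to the space of sections of the bundle $\Top(TX)/\OO(TX)$ over $X$ is realized by a smooth $X$-bundle over $P$ with a topological trivialization. Its vertical tangent bundle is the vector bundle over $P\times X$ given by the map \cite[Essay V]{KS}, \cite{BL}.
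\end{enumerate}

We need one more quoted result. Put
$$E(V)=\GG(V)/\Top(V),\qquad E_\infty(V)=\operatorname*{hocolim}_k E(V\oplus\R^k),$$
$$H(V)=\hofib\bigl(E(V)\to E_\infty(V)\bigr).$$
The inclusion $0\subset V$ induces an equivalence $\GG/\Top=E_\infty(0)\to E_\infty(V)$. Since $E(0)$ is contractible, $H(0)\simeq\Omega(\GG/\Top)$. Let $\sigma$ be the sign representation of the group $C_2$ of order two.

\begin{thm}\label{calc}
There are a spectrum $\Theta$ with an action of $C_2$ and a map
$$H(V)\longrightarrow\Omega^\infty\bigl((S^{V\otimes\sigma}\wedge\Theta)_{hC_2}\bigr),$$
natural in $V$ up to a chain of natural weak equivalences, such that:
\begin{enumerate}
\item $\pi_i\Theta=0$ for $i\leq2$, $\pi_3\Theta\cong\Z/2$, and $\pi_4\Theta$ is finite;
\item the map is $(r+5)$-connected if $r=\dim V$ is sufficiently large.
\end{enumerate}
\end{thm}

The map is the first Taylor approximation of $H$ in the sense of \cite{Wei2}; compare \cite{WW}. The spaces $\Top(\R^{r+1})/\Top(\R^r)$ form Waldhausen's spectrum $A(*)$ \cite{Wal,WJR}. By Igusa's theorem \cite{Igu}, they approximate it in a range which exceeds $r$ by an amount tending to infinity. By (T4), the corresponding spaces for $\GG$ form the sphere spectrum. Hence $\Theta$ is the smooth Whitehead spectrum of a point, and (2) follows. The groups in (1) are computed in \cite{BW,Rog}.

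In particular, for large $r$ the space $H(\R^r)$ is $(r+2)$-connected, $\pi_{r+3}H(\R^r)\cong\Z/2$, and $\pi_{r+4}H(\R^r)$ is finite.

\section{Antipodal maps and the diagonal}

\begin{defn}
Let $M$ be a manifold and $\Delta\subset M\times M$ the diagonal. A \emph{symmetric normal microbundle} of $M$ consists of a flip-invariant open neighborhood $W$ of $\Delta$ and a continuous map $m:W\to M$ such that $m(x,y)=m(y,x)$, $m(x,x)=x$, and $m$ is a microbundle with zero section $\Delta$.
\end{defn}

\begin{prop}\label{mid}
A manifold with a $G$-metric has a symmetric normal microbundle.
\end{prop}

\begin{proof}
Let $W=\{(x,y):|xy|<\min(\rho(x),\rho(y))\}$. By Remark \ref{rho}, this set is open and each $(x,y)\in W$ has a unique midpoint $m(x,y)$. If $(x_i,y_i)\to(x,y)$ in $W$, then the points $m(x_i,y_i)$ lie in a compact set, and each of their accumulation points is a midpoint of $(x,y)$. So $m$ is continuous.

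Consider $\Phi:W\to M\times M$ given by $\Phi(x,y)=(m(x,y),x)$. If $\Phi(x,y)=(z,x)$, then either $x=y=z$, or $x-z-y$ and $|zy|=|zx|$. By axiom (iv), $y$ is determined by $z$ and $x$: it is the antipode of $x$ with respect to $z$. Thus $\Phi$ is injective, and by invariance of domain it is an open embedding. It fixes $\Delta$ and carries $m$ to the first projection. Hence $(W,m)$ is a microbundle, isomorphic to the tangent microbundle.
\end{proof}

On the fiber $m^{-1}(z)$ the flip is the antipodal map with center $z$ of \cite{BHR}. We now use these maps to twist the microbundle.

Let $\lambda$ be the canonical line bundle over $\RP^N$ and $t=w_1(\lambda)$. For an $\R^p$-bundle $\beta$ over a space $B$, define an $\R^{2p}$-bundle over $B\times\RP^N$ by
$$\Ind\beta=(\beta\oplus\beta)\times_{C_2}S^N,$$
where $C_2$ exchanges the summands and acts antipodally on $S^N$. The operation $\Ind$ preserves Whitney sums, and $\Ind\xi\cong\xi\oplus(\xi\otimes\lambda)$ for a vector bundle $\xi$. Consequently the stable class
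$$\Ind_0\beta=\Ind\beta-p\lambda$$
depends only on the stable class of $\beta$, and it does so additively.

\begin{prop}\label{twist}
Suppose that an $n$-manifold $M$ with tangent bundle $\tau$ has a symmetric normal microbundle. Let $f:B\to M$ be a map from a finite complex. Then for every $N$ there is an $\R^n$-bundle $\nu$ over $B\times\RP^N$ with
$$\nu\sim n\lambda+\Ind_0f^*\tau-f^*\tau.$$
\end{prop}

\begin{proof}
The manifold $Q=(M\times M\times S^N)/C_2$ contains $M\times\RP^N$ as the image of $\Delta\times S^N$. Since $m$ is symmetric, it induces a map $(W\times S^N)/C_2\to M\times\RP^N$. Over an open subset of $\RP^N$ on which the double covering is trivial, this map is the product of $m$ with the identity. So it is a normal microbundle $\nu_M$ of $M\times\RP^N$ in $Q$, of rank $n$.

The tangent bundle of $Q$ restricts on $M\times\RP^N$ to $\Ind\tau\oplus T\RP^N$. By \cite[Theorem 5.9]{Mil}, this restriction is also isomorphic to $\tau\oplus T\RP^N\oplus\nu_M$. Pull back to $B\times\RP^N$ and cancel.
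\end{proof}

The stable class in this proposition is defined for every manifold. The antipodal maps supply the additional fact that it has a representative of rank $n$.

\section{Obstructions to lowering the rank of a bundle}

The Postnikov map $\Theta\to\Sigma^3H\F$ is equivariant for the trivial action on the target, because the space of automorphisms of $H\F$ is contractible. Theorem \ref{calc} thus gives a natural map
\begin{equation}\label{post}
H(V)\longrightarrow\Omega^\infty\bigl(\Sigma^3H\F\wedge(\RP^\infty)^{V\otimes\gamma}\bigr),
\end{equation}
where $\gamma$ is the canonical line bundle and the exponent denotes a Thom space. Put $u=w_1(\gamma)$, and let $b_j\in H_j(\RP^\infty)$ be dual to $u^j$. For $V=0$ the basis $(b_j)$ identifies the target of \eqref{post} with $\prod_{j\geq0}K(\F,3+j)$.

\begin{defn}
A pointed map $x:\Sigma A\to\GG/\Top$ has an adjoint $A\to H(0)$. Composing it with \eqref{post}, we obtain classes $\kappa_{4+j}(x)\in\widetilde H^{4+j}(\Sigma A)$ for $j\geq0$. If $d\geq4$ and
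$$x\in\pi_d\Map(Z,\GG/\Top)=[S^d\wedge Z_+,\GG/\Top],$$
we define the total class $k(x)\in\prod_iH^i(Z)$ by $\sum_j\kappa_{4+j}(x)=\iota_d\times k(x)$. Here $\iota_d$ generates $H^d(S^d)$.
\end{defn}

The classes $\kappa_j$ are natural with respect to suspensions of maps. The class $k(x)$ is natural in $Z$ and additive in $x$. A subscript on a total class will denote its component of that degree.

Let $\eta$ be a vector bundle of rank $r$ over a finite complex $Z$. We apply our functors to its fibers and write $\Gamma$ for spaces of sections. The inclusion $0\subset\eta$ identifies $E_\infty(\eta)$ with $Z\times\GG/\Top$, so there is a fibration sequence
\begin{equation}\label{fib}
\Gamma H(\eta)\longrightarrow\Gamma E(\eta)\longrightarrow\Map(Z,\GG/\Top).
\end{equation}
Let $\partial$ be its connecting homomorphism.

\begin{lemma}\label{local}
Let $r$ be sufficiently large, $d\geq4$, and $\dim Z\leq e:=r+4-d$. Then $\pi_{d-1}\Gamma H(\eta)\cong H^e(Z)$, and under this isomorphism
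$$\partial x=\bigl(w(\eta)k(x)\bigr)_e\qquad\text{for all }x\in\pi_d\Map(Z,\GG/\Top).$$
\end{lemma}

\begin{proof}
Compose \eqref{post} with the Thom class of the bundle $\eta\otimes\gamma$ over $Z\times\RP^\infty$. This gives a map $H(\eta)\to K(\F,r+3)$. By Theorem \ref{calc}, on each fiber it induces an isomorphism on the lowest nonzero homotopy group. Since $S^{d-1}\wedge Z_+$ has dimension at most $r+3$, obstruction theory gives
$$\pi_{d-1}\Gamma H(\eta)\cong\widetilde H^{r+3}(S^{d-1}\wedge Z_+)=H^e(Z).$$

By naturality of \eqref{fib} for $0\subset\eta$, the element $\partial x$ is the image of the adjoint of $x$ under $H(0)\to H(\eta)$. On the targets of \eqref{post}, this map is induced by the zero section of $\eta\otimes\gamma$. The zero section pulls the Thom class back to the Euler class $\sum_iw_i(\eta)u^{r-i}$. Pairing this class with $\sum_j\kappa_{4+j}(x)b_j$, we get
$$\sum_iw_i(\eta)\,\kappa_{r+4-i}(x)=\iota_d\times\bigl(w(\eta)k(x)\bigr)_e.\qedhere$$
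\end{proof}

For a closed connected PL $d$-manifold $B$, let $c:B\to S^d$ collapse the complement of an open disc $D^d\subset B$. We use $c$ to regard an element of $[S^d\wedge Z_+,\GG/\Top]$ as a map on $B\times Z$. The next statement holds for every rank.

\begin{prop}\label{rank}
Let $B$ be a closed connected PL manifold of dimension $d\geq4$, $Z$ a finite complex, $\eta$ a vector bundle of rank $r$ over $B\times Z$, and $x\in[S^d\wedge Z_+,\GG/\Top]$. If $\eta+[x]$ is represented by an $\R^r$-bundle $\nu$, then
$$\bigl(w(\eta|_Z)\,k(x)\bigr)_e=0\qquad\text{for all }e\geq r+4-d.$$
Here $\eta|_Z$ is the restriction to $\{\mathrm{point}\}\times Z$.
\end{prop}

\begin{proof}
Fix $e$. Adding a trivial bundle to $\eta$ and $\nu$, we may assume that $e=r+4-d$. Next replace $Z$ by $Z\times\RP^a$, and add $a$ copies of the canonical line bundle of the new factor. This increases $r$ and $e$ by $a$ and multiplies the total class by $(1+t')^a$, where $t'$ generates $H^1(\RP^a)$. The old component of degree $e$ is the coefficient of $t'^a$ in the new component of degree $e+a$. So we may assume that $r$ is as large as we please. Finally, restriction to the $e$-skeleton is injective on $H^e$, so we may assume that $\dim Z\leq e$. Then $Y=B\times Z$ has dimension at most $r+4$.

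The isomorphism $\nu\sim\eta+[x]$ and the trivialization given by $x$ define a stable fiber homotopy equivalence from $\nu$ to $\eta$. As $r+4\leq2r-3$, fact (T4) lets us destabilize it. That is, there are a vector bundle $\eta'$ of rank $r$, a stable isomorphism $\eta'\sim\eta$, and a fiber homotopy equivalence $\nu\to\eta'$, which together induce the given stable equivalence. The pair consisting of $\nu$ and this equivalence is a lift of the section $x$ through the fibration
$$E(\eta')\longrightarrow E_\infty(\eta')\simeq Y\times\GG/\Top.$$
Its fiber $H(\R^r)$ is $(r+2)$-connected with $\pi_{r+3}\cong\Z/2$. Hence the primary obstruction to lifting $x$, a class in $H^{r+4}(Y)$, vanishes.

Outside $D^d\times Z$ the map $x$ is constant, and the base section provides a lift there. So the primary obstruction is the image of a relative class in
$$H^{r+4}(D^d\times Z,\partial D^d\times Z)\cong H^e(Z).$$
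Over $D^d\times Z$ the bundle $\eta'$ is pulled back from $Z$, and the relative class is the element $\partial x$ of Lemma \ref{local} for the bundle $\eta'|_Z$. By the K\"unneth formula, the relative group injects into $H^{r+4}(Y)$. Therefore $\partial x=0$. Since $w(\eta')=w(\eta)$, Lemma \ref{local} completes the proof.
\end{proof}

\section{Nontriviality of the obstruction}

From now on $d$ is a positive multiple of $4$ and $\zeta$ is a generator of $\pi_d(\GG/\Top)$. Taking $Z$ to be a point, we have $k(\zeta)\in\F$.

\begin{prop}\label{one}
$k(\zeta)=1$.
\end{prop}

\begin{proof}
Suppose that $k(\zeta)=0$. We shall construct a smooth fiber bundle and compute the index of a family of operators on it in two ways.

\emph{Step 1: the fiber bundle.} Let $X'$ be a product of many copies of $\mathbb HP^2$. Put $X=X'$ if $d=4$, and $X=S^{d-4}\times X'$ otherwise. Then $X$ is a simply connected spin manifold without cohomology in odd degrees. Its dimension $r$ is large and divisible by $4$, and $X'$ has signature $1$. Let $x\in\pi_4\Map(X,\GG/\Top)$ be the pullback of $\zeta$ under the projection $S^4\wedge X_+\to S^4\wedge S^{d-4}=S^d$. This projection is a suspension, so $k(x)=0$. By Lemma \ref{local}, $x$ lifts to some $z\in\pi_4\Gamma E(TX)$.

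Consider the fibration sequence
$$\Gamma\bigl(\Top(TX)/\OO(TX)\bigr)\longrightarrow\Gamma\bigl(\GG(TX)/\OO(TX)\bigr)\longrightarrow\Gamma E(TX).$$
By (T4), for $i\leq r+3$ the $i$th homotopy group of the fiber of $\Top(\R^r)/\OO(\R^r)\to\Top/\OO$ is $\pi_{i+1}H(\R^r)$, which is finite. With (T1), this shows that $\pi_i(\Top(\R^r)/\OO(\R^r))$ is finite for $i\leq r+3$. Hence the first space of the sequence has finite $\pi_3$. So there is an even $q>0$ such that $qz$ is the image of an element
$$y\in\pi_4\Gamma\bigl(\GG(TX)/\OO(TX)\bigr).$$
This element is a vector bundle $T$ of rank $r$ over $S^4\times X$, with a fiber homotopy equivalence to $TX$. As a topological bundle $T\sim TX+q[x]$, so (T3) gives
\begin{equation}\label{L}
\langle L(T),[S^4\times X]\rangle=\pm8q\cdot\operatorname{sign}(X')=\pm8q.
\end{equation}

Let $P=S^3\cup_qD^4$ be the Moore space and $p:P\to S^4$ the pinch map. The composite of $p$ with the self-map of $S^4$ of degree $q$ is null-homotopic. Therefore $y\circ p$ lifts to $\Gamma(\Top(TX)/\OO(TX))$. By (T5) we obtain a smooth $X$-bundle over $P$ with a topological trivialization. Its vertical tangent bundle, together with the induced fiber homotopy equivalence to $TX$, is $(p\times1)^*T$.

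Let $S^\pm$ be the half-spinor bundles of the vertical tangent bundle. Consider the family of Dirac operators twisted by $S^+$,
$$D:\Gamma(S^+\otimes S^+)\longrightarrow\Gamma(S^-\otimes S^+).$$
Since $4\mid r$, this is a family of real operators, with an index in $KO(P)$.

\emph{Step 2: the analytic index.} The source of $D$ consists of the even forms in the $(+1)$-eigenspace of the Hodge involution. The target consists of the odd forms in the $(-1)$-eigenspace, and $D$ is the restriction of the Hodge--de Rham operator \cite{LM}. As $X$ has no odd cohomology, the cokernel is zero. The kernels form a maximal positive subbundle of the bundle of fiberwise real cohomology, for the intersection form with the usual degree-dependent signs. The topological trivialization trivializes this bundle together with its form. The space of maximal positive subspaces of a nondegenerate form is contractible, so the kernel bundle is trivial. Thus the index of $D$ vanishes in $\widetilde{KO}(P)$.

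\emph{Step 3: the topological index.} The bundle $T$ is spin. Compare its $KO$-theory Thom class with that of $TX$ by means of the fiber homotopy equivalence, and write $U(T)=v\cdot U(TX)$ with a unit $v\in KO(S^4\times X)$. The bundle $S^+(T)$ is real or quaternionic according as $r\equiv0$ or $4\pmod8$, so it defines a class in $KO^r(S^4\times X)$. Put
$$I=\mathrm{pr}_!\bigl(v^{-1}S^+(T)\bigr)\in KO(S^4),$$
where $\mathrm{pr}_!$ is the Gysin map of the product family with the spin structure of $X$.

By the index theorem for real families \cite{AS,LM}, the index of $D$ is the image of $S^+$ under the Gysin map of our smooth bundle. A Gysin map is defined by Poincar\'e duality, so it depends only on the underlying topological bundle and on the Thom class of the vertical tangent microbundle. The underlying bundle is $P\times X$, and the Thom class is the pullback of $v\cdot U(TX)$. Hence the index of $D$ is $p^*I$.

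Since $\ch v=\hat A(TX)\hat A(T)^{-1}$, we have
$$\ch I=\int_X\hat A(T)\ch S^+(T)=\frac12\int_X\Bigl(\prod_{i=1}^{r/2}\frac{x_i}{\tanh(x_i/2)}\pm\mathrm e(T)\Bigr),$$
where the $x_i$ are the formal roots of $T$. The Euler class $\mathrm e(T)$ has degree $r$ and contributes only to the rank of $I$. The component of degree $r+4$ of the product is $2^{r/2}\,2^{-(r+4)/2}=1/4$ times that of $L(T)$. By \eqref{L},
$$\langle\ch I,[S^4]\rangle=\pm q.$$
A generator of $\widetilde{KO}(S^4)\cong\Z$ has Chern character $\pm2$, so the reduced part of $I$ is $q/2$ times a generator. The kernel of $p^*:\widetilde{KO}(S^4)\to\widetilde{KO}(P)$ consists of the multiples of $q$. Hence the reduced part of $p^*I$ is nonzero, which contradicts Step 2.
\end{proof}

\section{Manifolds with a symmetric normal microbundle}

We first calculate the effect of $\Ind_0$ on $[\zeta]$. We identify $\prod_iH^i(\RP^\infty)$ with $\F[[t]]$. For maps defined on $S^d\wedge\RP^\infty_+$, the class $k$ is determined by the restrictions to the spaces $\RP^N$.

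\begin{lemma}\label{square}
There is $s\in[S^d\wedge\RP^\infty_+,\GG/\Top]$ such that:
\begin{enumerate}
\item $[s]\sim\Ind_0[\zeta]$ over $S^d\times\RP^N$ for every $N$;
\item $k(s)$ is divisible by $t^{d+1}$;
\item $(1+t)^dk(s)$ is a polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $\zeta$ by an $\R^a$-bundle $\beta$ with a fiber homotopy trivialization which is an isomorphism over the base point. Put
$$J=(S^d\times S^d\times S^\infty)/C_2,$$
and let $J_0\subset J$ be the copy of $\RP^\infty$ given by the base point. The bundle $\beta\times\beta$ and its trivialization are equivariant for the flip. They descend to a bundle over $J$ with a fiber homotopy equivalence to $\R^a\oplus a\lambda$, which is an isomorphism over $J_0$. This defines a map
$$\bar s:J/J_0\to\GG/\Top.$$
Let $s$ be the restriction of $\bar s$ to the diagonal. Then (1) holds by construction.

To prove (2), note that the wedge $S^d\vee S^d$ gives a subspace $S^d\wedge S^\infty_+\simeq S^d$ of $J/J_0$. The quotient by this subspace is the Thom space of the oriented bundle $\R^d\oplus d\lambda$ over $\RP^\infty$. Hence the reduced cohomology of $J/J_0$ below degree $2d$ is concentrated in degree $d$, for any coefficients. Moreover, $H^{2d}(J/J_0;\Z_{(2)})$ restricts isomorphically to $H^{2d}(S^d\times S^d;\Z_{(2)})$.

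On $S^d\times S^d$ the map $\bar s$ is the Whitney sum of the two pullbacks of $\zeta$. Write $\iota=\ell_d(\zeta)$, and let $\iota',\iota''$ be its two pullbacks. By (T3) and the multiplicativity of $L$,
$$1+8\sum_i\ell_{4i}(\bar s)=(1+8\iota')(1+8\iota'')\quad\text{on }S^d\times S^d.$$
So there $\ell_d(\bar s)=\iota'+\iota''$ and $\ell_{2d}(\bar s)=8\iota'\iota''$. It follows that $\ell_d(s)=2\iota$, and that $\ell_{2d}(\bar s)$ is divisible by $8$ on $J/J_0$. Since
$$H^{2d}(S^d\wedge\RP^\infty_+;\Z_{(2)})\cong H^d(\RP^\infty;\Z_{(2)})\cong\Z/2,$$
we get $\ell_{2d}(s)=0$. The other classes of (T3) of degree at most $2d$ vanish already on $J/J_0$.

Thus, on $S^d\wedge\RP^d_+$, all the classes of (T3) take the same values on $s$ and on the constant family $2\zeta$. The difference of these two elements is therefore $2$-locally trivial, so it has odd order. As $k$ is additive with values in an $\F$-vector space, $k(s)$ restricts to $2k(\zeta)=0$ on $\RP^d$. This proves (2).

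By (T2), the class $[\zeta]$ is represented by an $\R^d$-bundle $\beta_d$. Then $\Ind\beta_d$ is an $\R^{2d}$-bundle which represents $(\R^d\oplus d\lambda)+[s]$. Apply Proposition \ref{rank} with $B=S^d$, $Z=\RP^N$ and $r=2d$, for all $N$. It shows that $(1+t)^dk(s)$ has no terms of degree $d+4$ or higher. This proves (3).
\end{proof}

All our main results follow from the next theorem.

\begin{thm}\label{general}
Let $M$ be an $n$-manifold with a symmetric normal microbundle and tangent bundle $\tau$. Let $d\leq n$ be a positive multiple of $4$, and $\zeta$ a generator of $\pi_d(\GG/\Top)$. Then for every closed connected PL $d$-manifold $B$ and every map $f:B\to M$, the stable class $f^*\tau-c^*[\zeta]$ is not represented by a vector bundle.
\end{thm}

\begin{proof}
Suppose that $f^*\tau\sim\xi+c^*[\zeta]$ for a vector bundle $\xi$. Since $\dim B\leq n$, we may take $\xi$ of rank $n$. Then $n\lambda+\Ind_0\xi-\xi\sim\xi\otimes\lambda$. By Proposition \ref{twist} and Lemma \ref{square}(1), for every $N$ there is an $\R^n$-bundle $\nu$ over $B\times\RP^N$ with
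$$\nu\sim\xi\otimes\lambda+[s-\zeta].$$
Here $\zeta$ is regarded as a constant family over $\RP^N$. The restriction of $\xi\otimes\lambda$ to $\RP^N$ is $n\lambda$. By Propositions \ref{rank} and \ref{one}, the power series
$$R(t)=(1+t)^n\,k(s-\zeta)=(1+t)^n\bigl(1+k(s)\bigr)$$
has no terms of degree $n+4-d$ or higher. In particular it has none of degree $n$ or higher.

On the other hand,
$$R(t)=(1+t)^{n-d}\bigl((1+t)^d+(1+t)^dk(s)\bigr).$$
By Lemma \ref{square}(3), the second factor is a polynomial. By Lemma \ref{square}(2), its coefficient of $t^d$ is $1$. So $R$ is a nonzero polynomial of degree at least $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $M$ carries a $G$-metric and $\ks(M)\neq0$. Then $n=\dim M\geq4$. By Thom's theorem, every mod $2$ homology class is represented by a map from a closed smooth manifold. Hence there are a closed connected smooth $4$-manifold $B$ and a map $f:B\to M$ with $f^*\ks(M)\neq0$.

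Let $\zeta$ generate $\pi_4(\GG/\Top)$. By (T3), the class $\ks(c^*[\zeta])$ is also the nonzero element of $H^4(B)\cong\F$. So $f^*\tau-c^*[\zeta]$ has $\ks=0$. By (T1) it lifts to $B\PL$, and then to $B\OO$ because $\dim B=4$. This contradicts Proposition \ref{mid} and Theorem \ref{general}.

The last assertion follows from (T1) for $n\geq5$. It is classical for $n\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
If $M$ carries a $G$-metric, then it has a PL structure by Theorem \ref{main}, and so it is smoothable by (T1). Conversely, the distance function of a complete Riemannian metric satisfies the axioms of Definition \ref{bus}.
\end{proof}

\section{Examples}

\begin{proof}[Proof of Theorem \ref{ex}]
Freedman's closed simply connected $4$-manifold $M_{E_8}$ with intersection form $E_8$ has $\ks\neq0$ \cite{FQ}. The same is true of its product with the torus $T^{n-4}$. By Theorem \ref{main}, this product carries no $G$-metric.

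Now let $d\geq8$ be divisible by $4$. Let $B^d$ be Milnor's closed PL manifold, obtained from the $E_8$-plumbing by coning off the boundary. It admits a degree one normal map to $S^d$ whose normal invariant generates $\pi_d(\GG/\Top)$ \cite{MM}. Hence its stable tangent bundle is $c^*[\zeta]$ for a generator $\zeta$. Let $n\geq d$, put $M=B^d\times T^{n-d}$, and let $f:B^d\to M$ be the inclusion of a factor. Then $f^*\tau-c^*[\zeta]\sim0$. By Proposition \ref{mid} and Theorem \ref{general}, the PL manifold $M$ carries no $G$-metric. Taking $d=8$ covers all $n\geq8$.
\end{proof}

\begin{remark}
Theorem \ref{main} also shows that none of the non-triangulable manifolds of dimension at least five \cite{Man} carries a $G$-metric. Combined with \cite{FG2}, it shows that a $G$-space whose small balls are convex is a PL manifold unless its dimension is four.
\end{remark}

\section{Epilogue}

The metric was used only in Proposition \ref{mid}. The proof there applies to any continuous operation $m(x,y)$, defined near the diagonal, which is commutative, idempotent and cancellative. So our obstructions also apply to manifolds with such an operation.

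Those obstructions are of order two, and they leave the following problems open.

\begin{que}
Is every manifold with a $G$-metric smoothable?
\end{que}

Two test cases are the $4$-manifold $M_{E_8}\# M_{E_8}$ and the PL $8$-manifold $B^8\#B^8$, where the summands have the same orientation. Neither is smoothable, and Theorems \ref{main} and \ref{ex} do not exclude them.

\begin{que}
Which manifolds have a symmetric normal microbundle? In particular, does $B^8\#B^8$ have one?
\end{que}

If it does, then a positive answer to the first question will have to use more of the geometry of geodesics than the antipodal maps.

\end{document}
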